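\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rm}{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CP{{\mathbb{CP}}^2}
\def\CPb{\overline{\mathbb{CP}}{}^2}
\def\Int{\operatorname{int}}

\begin{document}

\title[A pseudoconvex Brieskorn sphere]{A pseudoconvex Brieskorn sphere, and small exotic $4$-manifolds without $1$- and $3$-handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From the handle structure of knot surgeries on the rational elliptic surface we obtain a contractible Stein domain in $\C^2$ bounded by the Brieskorn sphere $\Sigma(2,3,13)$. This disproves a conjecture of Gompf. We also obtain infinitely many exotic copies of $\CP\#5\CPb$ without $1$- and $3$-handles.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

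How few handles can an exotic $4$-manifold have? Akbulut showed that the Dolgachev surface $E(1)_{2,3}$ needs no $1$- and $3$-handles \cite{a1}. In \cite{a2} he did the same for an infinite family of knot surgeries $E(1)_{K_n}$, and pointed to the problem of making the Betti number of such examples small. His examples have $b_2=10$, and later work on knot surgeries, such as \cite{ly}, does not lower this number. The smallest examples we know of are Yasui's exotic copies of $\CP\#k\CPb$ \cite{y}. They have no $1$- and $3$-handles for $7\le k\le 9$, and no $1$-handles for $k=6$.

Here we look again at knot surgery with twist knots. It turns a section of $E(1)$ into a torus. We show that at the expense of two nodal fibers this torus can be traded for a sphere whose exterior has a very simple handle structure. When the two fibers make up a cusp, the corresponding piece of the exterior is bounded by $\Sigma(2,3,13)$.

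This leads to a question in complex analysis. Gompf conjectured that no Brieskorn homology sphere other than $S^3$ has a pseudoconvex embedding in $\C^2$, that is, bounds a Stein domain there, with either orientation \cite{g}. The sphere $\Sigma(2,3,13)$ has been a test case, since it bounds a Mazur manifold in $\R^4$ \cite{ak}. Mark and Tosun excluded one of its orientations and showed that this Mazur manifold is not Stein \cite{mt1} (see also \cite{c}). They later proved that no Brieskorn sphere, oriented as a singularity link, is a hypersurface of contact type in $\R^4$ \cite{mt2}. Our main result is that the conjecture is false.

\begin{Thm}\label{stein}
There is a contractible Stein domain in $\C^2$ whose boundary is diffeomorphic to $\Sigma(2,3,13)$.
\end{Thm}

The same handle structure lowers the Betti number in Akbulut's problem from $8$ to $6$.

\begin{Thm}\label{small}
For every $k\ge5$ there are infinitely many mutually non-diffeomorphic exotic copies of $\CP\#k\CPb$ without $1$- and $3$-handles. There are also infinitely many exotic copies of $\CP\#4\CPb$ with no $1$-handles and two $3$-handles.
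\end{Thm}

The proofs go as follows. The Stein domain is $N\times I$ with one $2$-handle, where $N$ is the exterior of the figure-eight knot. We give $N\times I$ a Stein structure by lifting a version of Smale's ``derived from Anosov'' map to a contact embedding of a handlebody into itself. The attaching circle is then the Legendrian lift of a staircase curve in the plane, and its framing can be read off from the turns of the staircase. Mapping tori of contact embeddings were used to build Liouville domains by Huang \cite{h}, and studied further by Breen and Christian \cite{bc}. Homotopy balls made from a handlebody bundle and one $2$-handle go back to Casson and Gordon \cite{cg}. For Theorem~\ref{small} we extend the double node surgery of Fintushel and Stern \cite{fs3} to pairs of nodes whose vanishing cycles need not be parallel. We then rationally blow down a chain of the kind used in \cite{pss}, keeping track of the handles. The two sections can be read independently.

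\section{Construction of the Stein domain}

Let $T=\R^2/\Z^2$ and $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $D_0$ be a small round open disk about $0$, and put $T_0=T-D_0$. Isotope $A$ near $0$, keeping its four eigenrays invariant, to a diffeomorphism $\Phi$ which is the identity near $\overline{D}_0$. Let $M$ and $N$ be the mapping tori of $\Phi$ on $T$ and on $T_0$, with the convention $(u,0)\sim(\Phi u,1)$, and write $t$ for the coordinate on $[0,1]$. Thus $N$ is the exterior of the circle $c=\{0\}\times S^1$ in $M$. It is also the exterior of the figure-eight knot in $S^3$, and the $t$-circles on $\partial N$ are meridians of that knot.

Put $H=T_0\times I$. Then $N\times I$ is the mapping torus of $\Phi\times \mathrm{id}$ on $H$, and $Y=\partial(N\times I)$ is the mapping torus on $\partial H$. Let $\omega_0\subset\partial H$ be a simple closed curve consisting of an essential arc of slope $v_0=(1,0)$ in one face of $H$, an essential arc of slope $v_1=(0,1)$ in the other face, and two spanning arcs of $\partial T_0\times I$. Pick a point $q$ on a spanning arc. Let $\omega\subset Y$ be the knot which runs once along $\omega_0$ while rising from $(q,0)$ to $(q,1)$, framed by the vector field $\partial_t$. Define
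\[
W=(N\times I)\cup_\omega(\text{$2$-handle}).
\]
There are many choices of $\omega_0$, since the spanning arcs may wind. The first lemma holds for all of them.

\begin{Lem}\label{top}
$\partial W=\pm\Sigma(2,3,13)$, and $W$ embeds smoothly in $\R^4$.
\end{Lem}

\begin{proof}
For $v=v_i$ put $w=Av-v$. Then $(v,w)$ is a basis of $\Z^2$, positive for $i=0$ and negative for $i=1$. In this basis
\[
A=\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
So $\Phi$ is a product of Dehn twists of opposite handedness along $v$ and $w$. This holds rel $\partial T_0$, because the shears map the cone spanned by $v,w$ into itself and so contribute no rotation at $0$. Hence $M$ is obtained from $T^3=T\times S^1$ by surgeries on copies of $v$ and $w$, with coefficients $-\epsilon_i$ and $\epsilon_i$, where $\epsilon_i=\pm1$ and $\epsilon_1=-\epsilon_0$.

Now fiber $T^3$ by the tori parallel to $v\times S^1$. The first surgery curve lies in a fiber and the second is a section. Surgery with coefficient $0$ on the section gives the open book with trivial monodromy, and coefficient $+1$ adds a right-handed boundary twist $t_\partial$. So $M$ has a genus one open book with monodromy $(t_{v_i}t_\partial)^{\epsilon_i}$. One of its pages, $R_i$, is a regular neighborhood of $c\cup v_i$ in $v_i\times S^1$, and is tangent to $\partial_t$.

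The manifold $Y$ is the union of two copies of $N$. We use $R_0$ in the first and $R_1$ in the second. The copies inherit opposite orientations, so with respect to $Y$ the two monodromies have the same exponent $\epsilon$. The two annuli (spanning arc)$\times S^1$ join $R_0\cap N$ to $R_1\cap N$. Arrange that $\omega$ rises only within one of these annuli, and absorb $\partial N\times I$ into the second copy of $N$. Then $\omega$ is the union of two arcs $\kappa_i\subset R_i\cap N$, with the page framings. The gluing map of the two tori extends to a diffeomorphism $g:R_0\times I\to R_1\times I$ of thickened pages, which preserves pages and takes $c$ to $c$ and $\kappa_0$ to $\kappa_1$. Since $\omega$ goes once around the $t$-direction, $g(v_0)=t_c^{\pm1}(v_1)$. This curve meets $v_1$ once.

The manifold $(R_0\times I)\cap N$ is a collar of $\partial N$ with one $1$-handle, whose core is $\kappa_0$. Its double along $\partial N$ lies in $Y$. Surgery on the doubled core $\omega$, with the doubled framing, turns this double into $\partial(R_0\times I)\times I$. Therefore
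\[
\partial W=(M-R_0\times I)\cup_g(M-R_1\times I).
\]
This is the open book whose monodromy is the product of the two monodromies, namely $(t_at_bt_\partial^2)^\epsilon$ with $a,b$ meeting once. As $t_\partial=(t_at_b)^6$, the monodromy is $(t_at_b)^{13\epsilon}$. So $\partial W$ is the $13$-fold cyclic branched cover of a trefoil, which is $\pm\Sigma(2,3,13)$.

For the embedding we use Zeeman's twist spinning trick \cite{z}. Glue two copies of $N\times I$ by the diffeomorphism of $Y$ which twists $\partial N\times I$ once in the meridian direction $t$. The result is $(N\times S^1_s)\cup(T^2\times D^2)$, with $\partial D^2$ attached along $t\pm s$. The diffeomorphism $(p,s)\mapsto(p,s\mp t(p))$ of $N\times S^1$ takes this curve to the meridian, so the result is $S^3\times S^1$. The loop $\omega$ generates its fundamental group, hence is isotopic to a circle factor, and surgery on it with either framing gives $S^4$. Perform this surgery inside a collar $Y\times I$ inserted between the two copies, using the given framing of $\omega$. The collar becomes the trace of the surgery on $\omega\subset Y$ followed by its mirror image. Thus $W\subset S^4$.
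\end{proof}

We now choose $\omega_0$ and put a contact structure on $Y$. Regard $T\times S^1$ as the space of oriented tangent lines to $T$, with angle coordinate $\ell$ and contact form
\[
\lambda=\cos\ell\,du_2-\sin\ell\,du_1 .
\]
Immersed curves in $T$ lift to Legendrian curves. Orientation preserving diffeomorphisms of $T$ lift to contactomorphisms which preserve the coorientation.

The matrix $A$ maps a closed neighborhood $I^+$ of the interval of directions $[0,\pi/2]$ into $(0,\pi/2)$. Let $\rho$ be a radial diffeomorphism $r\mapsto re^{\varphi(\log r)}$, supported in a small disk about $0$ and equal to multiplication by $3$ near $0$. By making $|\varphi'|$ small we ensure that $d\rho$ moves directions as little as we like. Then $f=\rho A$ still maps the directions in $I^+$ into $(0,\pi/2)$. Take $D_0$ so small that $f=3A$ near $\overline D_0$. The symmetric matrix $3A$ has both eigenvalues greater than $1$, so the ellipses
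\[
D_t=(3A)^tD_0,\qquad 0\le t\le1,
\]
increase from $D_0$ to $D_1=f(D_0)$. Let $\ell_*\in(0,\pi/2)$ be the expanding direction of $A$. Let $q_0\in\partial D_0$ be the point of the other eigenline in the second quadrant. The clockwise tangents to $\partial D_0$ at $q_0$ and to $\partial D_1$ at $f(q_0)$ have direction $\ell_*$.

Our staircase is the $C^1$ path in $\R^2$ made of the following five pieces.
\begin{enumerate}
\item Start at $q_0$ and go clockwise along $\partial D_0$.
\item Leave along the common tangent which has $D_0$ on its right and $D_0+(1,0)$ on its left. Its direction $\ell_-$ is slightly less than $0$.
\item Go counterclockwise along $\partial D_0+(1,0)$, for about a quarter turn.
\item Leave along the common tangent which has $D_0+(1,0)$ on its left and $D_1+(1,1)$ on its right. Its direction $\ell_+$ is slightly more than $\pi/2$.
\item Go clockwise along $\partial D_1+(1,1)$ to the point $f(q_0)+(1,1)$.
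\end{enumerate}
Along pieces (1), (3) and (5) the direction runs monotonically from $\ell_*$ to $\ell_-$, from $\ell_-$ to $\ell_+$, and from $\ell_+$ to $\ell_*$, respectively. For small $D_0$ the interval $I=[\ell_-,\ell_+]$ lies in $I^+$. From now on $H=T_0\times I\subset T\times S^1$, and $q=(q_0,\ell_*)$.

The lift of $f$ is a contact embedding $\psi:H\to\Int H$. Gluing $\partial H$ to $\partial\psi(H)$ by $\psi$ gives a closed contact manifold
\[
Y_\psi=(H-\Int\psi(H))/\psi .
\]
It is the orbit space of $\psi$ on $H-\bigcap_j\psi^j(H)$. It is also the boundary, with corners rounded, of
\[
X(H)=H\times[0,1]/(u,0)\sim(\psi u,1).
\]
The lifts of pieces (1)--(4) lie on $\partial H$, and the lift of (5) lies on $\partial D_1\times I$. Together they form an arc in $H-\Int\psi(H)$ from $q$ to $\psi(q)$. It closes up to a Legendrian knot $L\subset Y_\psi$, whose corners we round.

\begin{Lem}\label{framing}
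There is a diffeomorphism $X(H)\cong N\times I$ which takes $L$, with its contact framing minus one, to one of the framed knots $\omega$ above.
\end{Lem}

\begin{proof}
Let $V_0$ be the linear vector field $\log(3A)$, multiplied by a cutoff function which is supported in a small disk and equals $1$ near $\overline D_1$. Let $V_1$ be the vector field on $I$ induced by $\log A$. It points towards $\ell_*$. Then $V=V_0+V_1$ points into $H$ along $\partial H$. Let $\Psi_t$ be its flow.

Interpolating linearly in $\ell$, we isotope $\psi$ to $f\times A$ through embeddings which cover $f$ and agree near $\partial D_0\times I$. This does not disturb $L$. Next,
\[
f\times A=\Psi_1\circ(\Phi\times\mathrm{id}),
\]
where $\Phi$ is a diffeomorphism of $T_0$ of the kind chosen at the beginning of the section. This identifies $X(H)$ with $N\times I$. On the boundary, the point $(u,t)\in Y$ corresponds to $\Psi_t(u)$, and $\partial_t$ corresponds to $V$.

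Consider the rectangle of pairs $(u,\ell)$ with $u\in\partial D_t$, $0\le t\le 1$, where $\ell\in[\ell_*,\ell_+]$ is the clockwise tangent direction at $u$. It is tangent to $V$. Its sides are the lift of (5), the flow line from $q$ to $\psi(q)$, and two arcs in $\partial H$. These two arcs and the lifts of (1)--(4) form a curve $\omega_0\subset \partial H$ of the required type. The rectangle shows that $L$ runs once along $\omega_0$ while rising from $(q,0)$ to $(q,1)$. So $L=\omega$, and it remains to compare $V$ with the contact framing.

The contact framing is given by $\partial_\ell$. Let $\nu$ be the left normal of the staircase. At $\ell=0$ we have $\lambda\wedge d\lambda=du_1\wedge d\ell\wedge du_2$, so $(\dot L,\partial_\ell,\nu)$ is a positive frame. Write $V\equiv V'\partial_\ell+V''\nu$ modulo $\dot L$. On the curved pieces $V_0$ points out of the disk or ellipse, which lies on the right in (1) and (5) and on the left in (3). On the straight pieces $V_1$ points into $I$. So along the five pieces we have, in order,
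\[
V''>0,\qquad V'>0,\qquad V''<0,\qquad V'<0,\qquad V''>0 .
\]
At $q$ the gluing map $\psi$ preserves $V$, the direction of $\partial_\ell$ and the coorientation. Hence $(V',V'')$ makes exactly one negative turn along $L$.
\end{proof}

We use the following case of Avdek's Liouville connected sum \cite{av}. A \emph{contact handlebody} is a standard neighborhood $R\times[-1,1]$ of the ribbon $R$ of a Legendrian graph. Suppose two disjoint copies of it are embedded in the boundary of a Weinstein $4$-manifold, by contact embeddings preserving the coorientation. Attach $R\times[-1,1]\times[0,1]$ along them, reflecting $[-1,1]$ at one end. This amounts to attaching Weinstein $1$- and $2$-handles. The new contact boundary is obtained by removing the two handlebodies and gluing their convex boundaries by the reflection.

\begin{Lem}\label{wein}
$X(H)$ is a Weinstein domain with contact boundary $Y_\psi$.
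\end{Lem}

\begin{proof}
We first find a contact handlebody $H'\subset\Int H$ with $\psi(H)\subset\Int H'$. Consider the Legendrian graph
\[
\Lambda=\{u_2=\tfrac12,\ \ell=0\}\cup\{u_1=\tfrac12,\ \ell=\tfrac\pi2\}\cup\{u=(\tfrac12,\tfrac12),\ 0\le\ell\le\tfrac\pi2\}
\]
in $\Int H$. Let $\gamma_s$ be the contact lift of the flow on $T$ which multiplies $\tau_i=\tan\pi u_i$ by $e^s$, for $i=1,2$. The derivative of this flow is diagonal, with entries
\[
d_i=\frac{e^s(1+\tau_i^2)}{1+e^{2s}\tau_i^2}.
\]
The flow crosses $\partial D_0$ outwards and preserves the directions in $(0,\pi/2)$. So the compact set $K=\psi(H)$ stays in $\Int H$ for $s\ge0$.

We claim that $\gamma_s(K)$ approaches $\Lambda$ uniformly. At each point of $K$ one of the $|\tau_i|$, say $|\tau_2|$, exceeds a fixed positive constant. Then $u_2\to\frac12$ and $d_2=O(e^{-s})$. If at time $s$ the coordinate $u_1$ is also close to $\frac12$, the point is close to the third piece of $\Lambda$. Otherwise $e^s\tau_1$ is bounded, so $d_1$ is of order at least $e^s$. The slope $\tan\ell$, which is bounded on $K$, has been multiplied by $d_2/d_1=O(e^{-2s})$, so the point is close to the first piece. This proves the claim.

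Choose $s$ so that $\gamma_s(K)$ lies in the interior of a standard neighborhood $H_\Lambda\subset\Int H$ of $\Lambda$. Cutting off the contact Hamiltonian gives a contactomorphism $\gamma$, supported in $\Int H$, which equals $\gamma_s$ on $K$. Put $H'=\gamma^{-1}(H_\Lambda)$.

Now $\psi(H')\subset\Int H'$, and $H'-\Int\psi(H')$ is another fundamental domain for $Y_\psi$. The lines in the $[0,1]$ direction make $X(H)-\Int X(H')$ a collar, and identify both of its ends with the orbit space $Y_\psi$. So it is enough to treat $X(H')$.

Write $H'=R\times[-1,1]$. The boundary of the subcritical domain $R\times D^2$ is the open book $(R,\mathrm{id})$. It is the union of $H'$ and a second copy $H''$, glued by the reflection. Form the Liouville connected sum along $H''$ and $\psi(H')\subset H'$. The two reflections cancel. So the resulting Weinstein domain is $X(H')$, and its contact boundary is $(H'-\Int\psi(H'))/\psi=Y_\psi$.
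\end{proof}

\begin{proof}[Proof of Theorem~\ref{stein}]
By Lemmas~\ref{framing} and~\ref{wein}, $W$ is obtained from a Weinstein domain by attaching a Weinstein $2$-handle. So $W$ is a Stein domain \cite{e}.

We compute its fundamental group. Let $x,y\in\pi_1(T_0,q_0)$ be the generators which record crossing a line $u_1\in\Z$ to the right and a line $u_2\in\Z$ upwards. The loop around $\partial D_0$ is $\mu=xy^{-1}x^{-1}y$. Segments in the directions $(2,1)$ and $(1,1)$, starting just above and to the left of the origin, read $x^2y$ and $xy$. So
\[
\pi_1(N)=\langle x,y,t\mid txt^{-1}=x^2y,\ \ tyt^{-1}=xy\rangle ,
\]
and $t$ commutes with $\mu$. The staircase reads $xy^{-1}xyx^{-1}y=x\mu^{-1}y$. Thus the $2$-handle adds the relation $x\mu^{-1}yt=1$, that is, $y=\mu x^{-1}t^{-1}$. Substituting this in $x=tyt^{-1}y^{-1}$ gives
\[
x=\mu\,(tx^{-1}t^{-1})\,x\,\mu^{-1}=\mu y^{-1}x^{-1}\mu^{-1}=xy^{-1}x^{-2}\mu^{-1}.
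\]
Hence $\mu=(x^2y)^{-1}=tx^{-1}t^{-1}$, so $x=\mu^{-1}$ commutes with $t$. The first relation now gives $xy=1$ and the second gives $y=1$. Then $x=t=1$. Since $W$ has the homotopy type of a $2$-complex with Euler characteristic $1$, it is contractible.

By Lemma~\ref{top}, $\partial W=\pm\Sigma(2,3,13)$ and $W$ embeds in $\C^2$. After a reflection the embedding preserves orientation. As $W$ is contractible, the induced complex structure is homotopic to its Stein structure through almost complex structures. By Gompf's embedding theorem \cite{g}, a compact $4$-manifold in a complex surface with this property is smoothly isotopic to one on which the induced complex structure is Stein.
\end{proof}

\section{Construction of the exotic manifolds}

Let $Z\to\Delta$ be a genus one Lefschetz fibration over a disk, with two nodal fibers and a section $\sigma$. Let $J\subset\Delta$ be a properly embedded arc separating the critical values, and trivialize the fibration over $J$. Write $F$ for the fiber and $F_0$ for the fiber punctured at $\sigma$. Suppose that a simple closed curve $e\subset F_0$ meets each of the two vanishing cycles once. Let $\kappa\subset F_0$ be the essential arc disjoint from $e$.

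\begin{Lem}\label{trade}
For each $n\ge1$ there is a knot surgery $Z_n$ of $Z$ along a fiber, using a twist knot whose Alexander polynomial has leading coefficient $\pm n$, with the following property. For $\varepsilon=0,1$ there is a properly embedded disk $\sigma'\subset Z_n\#\varepsilon\CPb$ with $\partial\sigma'=\partial\sigma$ such that:
\begin{enumerate}
\item its relative self-intersection is that of $\sigma$ minus $2+2\varepsilon$, and for $\varepsilon=1$ it has intersection number $2$ with the exceptional sphere;
\item its exterior is obtained from a neighborhood $F_0\times D^2$ of a boundary fiber by attaching $2+\varepsilon$ handles of index two;
\item one of these handles has belt circle $\partial(\kappa\times J)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take coordinates $(e,z)\in(\R/\Z)^2$ on $F$, and use the same letters for the coordinate circles. We may assume that $\sigma$ is at $(0,0)$ and that the vanishing cycles are $z$ and $z+me$ for some $m\in\Z$. Replace a small disk around a point of $J$ by a punctured torus $\Sigma$, and extend the fibration and the section over it as products. Let $\alpha,\beta\subset\Sigma$ be curves meeting once, and let $J$ cross $\Sigma$ parallel to $\alpha$. Consider the disjoint tori
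\[
T_\alpha=\{z=\tfrac13\}\times\alpha,\qquad T_\beta=\{z=\tfrac23\}\times\beta,
\]
with product framings and meridians $\mu_\alpha,\mu_\beta$. On $T_\beta$ do the surgery killing $\beta+n\mu_\beta$. On $T_\alpha$ do the surgery which cuts along $F\times\alpha=T^3$ and reglues by
\[
\tau(e,z,\alpha)=(e-m\theta(z),\ z,\ \alpha+\theta(z)),
\]
where $\theta:S^1\to S^1$ has degree one and vanishes outside a short interval about $\frac13$. This surgery kills $\mu_\alpha\pm(\alpha-me)$. Call the result $Z_n$.

Rotating the $e$-circles by a map $\Sigma\to S^1$ which is trivial near $\partial\Sigma$ removes $m$ from the surgery slopes. The manifold $S^1_z\times\Sigma$ is the exterior of one Borromean ring after $0$-surgery on the other two, and our surgeries change these coefficients to $\pm1$ and $\pm1/n$. So $F\times\Sigma$ becomes $S^1_e$ times a twist knot exterior, and $Z_n$ is a knot surgery as stated.

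Let $\mathcal A$ be an annulus in the base, disjoint from $J$, consisting of a neighborhood of $\alpha$ and one finger on each side which reaches out to a critical value. We keep the fingers away from $\beta$. The rest of the base is a pair of pants $P$. It consists of collars of $\partial\mathcal A$ and a band with core $\beta\cap P$ and cocore $J$.

Before the surgery on $T_\beta$, the part $U$ over $\mathcal A$ is $T^3\times[-1,1]$ with a Lefschetz handle at each end. Represent $z+me$ by the graph of $m\theta$ plus a constant, and absorb $\tau$ into the upper attaching map. Then both attaching circles lie in tori $e=\mathrm{const}$, in the classes
\[
v_-=z,\qquad v_+=z+\alpha .
\]
Their fiber framings are given by $\partial_e$, which $\tau$ preserves, so they are also the framings given by these tori. Hence \emph{$U$ has a second Lefschetz fibration}, over $S^1_e\times[-1,1]$, with fiber $S^1_z\times S^1_\alpha$. Put its critical values at $p_\pm=(\frac12,\pm\frac12)$, with monodromy cuts running vertically to the boundary circles at heights $\pm1$. The annulus $T_\beta\cap U=c\times[-1,1]$ is a section of this fibration. Let $U_0$ be its exterior, which has punctured torus fibers. The old section meets $U$ in the annulus of circles $\alpha$ over $\{0\}\times[-1,1]$. Call its boundary circles $s_\pm$.

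One of $t_{v_-}^{\pm1}$ takes $v_+$ to $v_+-v_-=\alpha$. So there is a descending path from $p_+$ to $(0,-1)$, crossing the lower cut once and not crossing the line $e=0$, whose thimble $D_-\subset U_0$ is bounded by $s_-$. Here we use that a nonseparating curve in a punctured torus is determined by its slope. We choose a thimble $D_+$ bounded by $s_+$ in one of two ways.

For $\varepsilon=0$, take an ascending path from $p_-$ to $(0,1)$ which misses the first path. Above $p_+$ let it wind so as to cross the upper cut once, in the direction which turns $v_-$ into $v_--v_+=-\alpha$. Then $D_+$ is disjoint from $D_-$.

For $\varepsilon=1$, take a second path from $p_+$ which runs beside the first and then climbs the line $e=0$. Then $D_+$ meets $D_-$ transversely, at the critical point only, and $D_-\cup D_+$ is homologous rel boundary to the old annulus.

In both cases, replacing the annulus by $D_-\cup D_+$ turns the genus one section into a disk and lowers its normal Euler number by $2$. For $\varepsilon=0$ this disk is $\sigma'$. For $\varepsilon=1$ the homology class has not changed, so the double point is positive. We blow it up and let $\sigma'$ be the proper transform. This proves (1).

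Straighten the paths to vertical segments, with $p_+$ now below $p_-$. Then $U_0$ is built from its lower end by attaching two $2$-handles. The first is attached along $s_-$ and has core $D_-$. If $\varepsilon=0$, then $D_+$ is the cocore of the second. So the exterior of $\sigma'$ in $U_0$ is $N'\times I$, where $N'$ is the level between the handles. If $\varepsilon=1$, then $D_+$ is the cocore of the first. The blow-up replaces that handle by two: one along $s_-$ with its framing lowered by one, and a $(-1)$-framed one along a meridian of $s_-$. The proper transforms of $D_-$ and $D_+$ are the core of the former and the cocore of the latter. So the exterior is $N'\times I$ with one more $2$-handle on top, where $N'$ is the level between these two.

In either case $N'$ is obtained from the $F$-bundle over the lower boundary of $\mathcal A$ by an integral surgery on its section $s_-$ and by removing a neighborhood $\nu c$ of the curve $c$, which has slope $e$. Integral surgery on a section gives an open book with page $F_0$, and $c$ lies on a page. Observe that
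\begin{equation}\label{cb}
F_0\times I-\nu c\ =\ (\text{collar of }\partial\nu c)\ \cup\ (\text{$1$-handle with cocore }\kappa\times I).
\end{equation}
Applying this to one half of the open book, we see that $N'$ is the other half $F_0\times I$ with one $2$-handle. So $N'\times I$ is $F_0\times D^2$ with one $2$-handle, and the fibers in this half remain on the boundary.

The new meridian $\beta+n\mu_\beta$ crosses each torus $\partial\nu c$ once. So the $T^2\times D^2$ of the surgery on $T_\beta$ is attached to $U_0$ along $T^2\times(\text{arc})$, and is only a collar. Finally, the part over $P$ adds collars and the product of the arc $\beta\cap P$ with $F_0\times J-\nu c$. By \eqref{cb} this is one more $2$-handle, with cocore $\kappa\times J$. This proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Start with $E(1)$ and a section of square $-1$. Its monodromy factorization is $(t_at_b)^6$, or equivalently $(t_a^2t_b)^4$. Moving factors $t_a$ past factors $t_b$ brings it to the form
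\[
t_a^6\cdot(t_{b_1}t_{b_2})\cdot(t_at_{b_3})\cdot(t_at_{b_4}),
\]
where each $b_i$ meets $a$ once. Accordingly the base is the union of a disk $\Delta_0$ and a boundary sum $\Delta_1\natural\Delta_2\natural\Delta_3$. Over $\Delta_0$ we take a single $I_6$ fiber, a cycle of $(-2)$-spheres $\Theta_0,\dots,\Theta_5$ with $\Theta_0$ meeting the section. Lemma~\ref{trade} applies to $\Delta_1$ with $e=a$, and to $\Delta_2,\Delta_3$ with $e=a+b_3$ and $e=a+b_4$. We use it in two ways.
\begin{itemize}
\item[(A)] Take $\varepsilon=0$ over $\Delta_1$ and $\varepsilon=1$ over $\Delta_2$, and leave $\Delta_3$ alone.
\item[(B)] Take $\varepsilon=0$ over all three disks.
\end{itemize}
In both cases the section becomes a sphere $S$ of square $-7$.

Blow up the point $\Theta_0\cap\Theta_5$. Then blow up six more times, each time where the newest exceptional sphere meets $\Theta_0$. Call the exceptional classes $E_1,\dots,E_7$, and call the resulting manifold $\widetilde X_n$. Keeping the names of the spheres for their proper transforms,
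\[
S,\ \Theta_0,\ \dots,\ \Theta_5,\ E_1-E_2,\ \dots,\ E_5-E_6
\]
form a linear plumbing $C$, whose weights are the negatives of the entries of
\[
[7,9,2,2,2,2,3,2,2,2,2,2]=\frac{48^2}{48\cdot7-1}.
\]
Let $X_n$ be the rational blowdown \cite{fs1,p} which replaces $C$ by the rational ball $B=B_{48,7}$. Since $C$ has twelve spheres, $b_2^+(X_n)=1$, and $b_2^-(X_n)$ is $5$ in case (A) and $4$ in case (B).

\smallskip
We count the handles. Write $\widetilde X_n=Q\cup G$, where $Q$ is the part over $\Delta_0$ together with a neighborhood of $S$. By Lemma~\ref{trade}, $G$ is $F_0\times D^2$ with $2$-handles attached. Let $h$ be the handle over $\Delta_1$ given by part (3). In case (A) the two Lefschetz handles over $\Delta_3$ cancel the $1$-handles of $F_0\times D^2$, so $G-h$ is a ball with four $2$-handles. In case (B) it is a ball with two $1$-handles and five $2$-handles. We show that the rest of $X_n$, namely $(Q-C)\cup B\cup h$, is a ball with two $2$-handles.

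The plumbing $Q$ is obtained from $C$ by adding the spheres $E_6-E_7$ and $E_7$. The first adds a $2$-handle along the meridian of the last sphere of $C$, which is a core of a genus one Heegaard splitting of $\partial C$. The ball $B$ is $S^1\times B^3$ with a $2$-handle along a curve on the Heegaard torus of $S^1\times S^2$, framed by $-1$ relative to the torus \cite{lm}. That surgery only changes the gluing of the two solid tori. So $\partial B$ has a genus one splitting whose cores each pass once over the $1$-handle. The Heegaard torus of a lens space is unique up to isotopy \cite{b}. Hence the handle of $E_6-E_7$ cancels the $1$-handle of $B$, and leaves a ball with one $2$-handle.

The sphere $E_7$ closes up the cycle. It adds a round $1$-handle $S^1\times[-1,1]\times D^2$. The belt torus of this round handle is isotopic in $\partial Q$ to the plumbing torus of the node $\Theta_0\cap\Theta_5$, which is swept out by the vanishing cycle $a$ in the fibers over $\partial\Delta_0$. Seen from $Q$, the handle $h$ is attached along $\partial(\kappa\times J)$. This circle consists of two arcs on the boundary of the neighborhood of $S$, which miss the torus, and a copy of $\kappa$ over each end of $J$. In the trivialization over $J$, the arc $\kappa$ has slope $a$, while the torus has slope $a$ at one end and $t_{b_1}^{\pm1}(a)$ at the other. So the attaching circle crosses the belt torus exactly once. Split the round handle into a $1$-handle through the crossing and a $2$-handle. Then $h$ cancels the $1$-handle, as we wanted.

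Turning $G-h$ upside down, we find that $X_n$ consists of a $0$-handle, six $2$-handles and a $4$-handle in case (A). In case (B) it has no $1$-handles, seven $2$-handles and two $3$-handles. In particular $X_n$ is simply connected. Its signature is $-4$ or $-3$, so its form is odd. By Freedman's theorem it is homeomorphic to $\CP\#5\CPb$ or $\CP\#4\CPb$, respectively.

\smallskip
It remains to distinguish the smooth structures. For a simply connected $X$ with $b_2^+=1$, let $\mathfrak m(X)$ be the largest absolute value of a Seiberg--Witten invariant of $X$, over both chambers and all classes with zero-dimensional moduli space. The values in the two chambers differ by $1$, and for a fixed metric only finitely many of these classes have solutions. So $\mathfrak m(X)$ is finite, and it is at most $1$ for rational surfaces.

Let $d$ be the number of knot surgeries: $d=2$ in case (A) and $d=3$ in case (B). By the knot surgery formula \cite{fs2}, the class $(2d-1)F$ of the knot surgered $E(1)$ has invariant $\pm n^d$ in one chamber. By the blow-up formula the same holds in $\widetilde X_n$ for
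\[
K=(2d-1)F+(\text{sum of all the exceptional classes}).
\]
In both cases $K\cdot S=5$, $K\cdot\Theta_0=7$ and $K\cdot\Theta_5=1$, and $K$ vanishes on the other spheres of $C$. Thus $K\cdot u=-u^2-2$ for each sphere $u$ of $C$. The rational blowdown formula says that such a class descends to $X_n$ with the same dimension and, up to sign, the same invariant, for period points orthogonal to $C$ (see \cite{fs1,p}, and \cite{pss} for $b_2^+=1$). So $\mathfrak m(X_n)\ge n^d-1$. Therefore $X_n$ is exotic for $n\ge2$, and infinitely many of the $X_n$ are mutually non-diffeomorphic. Blowing up adds a $2$-handle and does not decrease $\mathfrak m$, which gives all $k>5$.
\end{proof}

\begin{Rm}
Apply Lemma~\ref{trade} with $\varepsilon=0$ to a cusp neighborhood in $E(1)$. The exterior of $\sigma'$ is a thickened $3$-manifold with one $2$-handle, and its boundary is the open book $t_at_bt_\partial^2$. This piece of the knot surgered $E(1)$ is what suggested the definition of $W$ in Section~1.
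\end{Rm}

\begin{Rm}
Theorem~\ref{small} does not determine the smallest Betti number. An exotic $S^4$ or $\CP$ needs $1$- or $3$-handles, so the cases $2\le b_2\le5$ remain. We do not know whether the two $3$-handles in case (B) can be cancelled.
\end{Rm}

\end{document}
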